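\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Coll}{Coll}

\begin{document}
\title[The Sandpile Group of a Random Regular Graph]{The Rank of the Sandpile Group of a Random Regular Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{rank} of a finite abelian group is its least number of generators. For every fixed $d\geq 3$ we find the limiting distribution of the rank of the sandpile group of a random $d$-regular directed graph. In particular, this group is cyclic with limiting probability $0.8469\ldots$. For a random undirected $d$-regular graph on $n$ vertices, where the rank was known only to be $o(n)$, we show that it is bounded in probability, and we find the limiting probability that it is at most $r$ for every $r\geq 2$.
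\end{abstract}
\maketitle

\section{Introduction}

Here is an elementary way to make one prime divide many spanning tree counts. Let $G$ be a $d$-regular multigraph on $n$ vertices, and let $p$ be a prime. A function $f$ from the vertices to $\F_p$ is \emph{harmonic} if, for each vertex $x$, its sum over the neighbors of $x$ equals $df(x)$. A \emph{switch} replaces two disjoint edges $aa'$ and $bb'$ by $ab'$ and $ba'$.

\begin{lemma}\label{teaser}
If $G$ has four linearly independent harmonic functions, then $p$ divides the number of spanning trees of every graph obtained from $G$ by a switch.
\end{lemma}

\begin{proof}
The harmonic functions with $f(a)=f(b)$ and $f(a')=f(b')$ form a space of dimension at least two, and they remain harmonic after the switch. Some nonzero member of this space vanishes at a prescribed vertex. The reduced Laplacian of the new graph is therefore singular modulo $p$, and its determinant is the number of spanning trees.
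\end{proof}

There are on the order of $n^2$ switches. On the other hand, a connected $d$-regular graph has at most $d^n$ spanning trees, and a number of this size has only $O(n/\log n)$ prime factors. The mismatch suggests that few graphs satisfy the hypothesis of Lemma~\ref{teaser} for any large prime at all. We will prove this, and use it to count the generators of the \emph{sandpile group} $SP(G)$. This is an abelian group whose order is the number of spanning trees. The rank of its Sylow $p$-subgroup, written $\rank_p SP(G)$, is the dimension of the space of harmonic functions modulo constants, and $\rank SP(G)=\max_p\rank_p SP(G)$.

Levine \cite{Levine}, settling a conjecture of Toumpakari \cite{Toumpakari}, computed these Sylow ranks for a ball in the $d$-regular tree with its boundary collapsed to a point. There the rank grows in proportion to the number of vertices. Random regular graphs are finite models of the same tree with no boundary, and their behavior turns out to be quite different.

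Fix $d\geq3$. Let $D_n$ be the directed graph on $[n]=\{1,\ldots,n\}$ with edges $x\to\pi_j(x)$, where $\pi_1,\ldots,\pi_d$ are independent uniform permutations. For even $n$, let $H_n$ be the union of $d$ independent uniform perfect matchings of $[n]$. Put
\[
a_p(k)=p^{-k^2}\,\frac{\prod_{i>k}(1-p^{-i})}{\prod_{i=1}^k(1-p^{-i})},
\qquad
b_p(k)=\frac{\prod_{i\geq0}(1-p^{-2i-1})}{\prod_{i=1}^k(p^i-1)}.
\]
When $d$ is even, replace $b_2(k)$ by $2^kb_2(k)$ for odd $k$, and by $0$ for even $k$.

\begin{theorem}\label{main}
For every $d\geq3$,
\begin{align*}
\lim_{n\to\infty}\PP\big(\rank SP(D_n)\leq r\big)&=\prod_p\sum_{k=0}^r a_p(k) &&\text{for all } r\geq1,\\
\lim_{n\to\infty}\PP\big(\rank SP(H_n)\leq r\big)&=\prod_p\sum_{k=0}^r b_p(k) &&\text{for all } r\geq2.
\end{align*}
In particular,
\[
\lim_{n\to\infty}\PP\big(SP(D_n)\text{ is cyclic}\big)=\frac1{\zeta(6)}\prod_{i\geq4}\frac1{\zeta(i)}=0.8469\ldots.
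\]
\end{theorem}

For instance, the sandpile group of the random cubic graph $H_n$ is generated by two elements with limiting probability about $0.977$. The case $r=1$ for $H_n$ is not covered, and we do not settle it.

M\'esz\'aros \cite{Meszaros} found the limiting joint law of any fixed finite set of Sylow subgroups in both models. For the group as a whole he proved that $\rank SP(H_n)=o(n)$. What separates his results from Theorem~\ref{main} is the contribution of primes that grow with $n$, which may be exponentially large. That contribution is the subject of this paper.

\begin{theorem}\label{large}
There is a constant $C=C(d)$ such that, uniformly in $P\geq1$,
\begin{align*}
\PP\big(\rank_p SP(D_n)\geq2\text{ for some prime }p>P\big)&\leq CP^{-1/2}+o(1),\\
\PP\big(\rank_p SP(H_n)\geq3\text{ for some prime }p>P\big)&\leq CP^{-1/2}+o(1).
\end{align*}
\end{theorem}

How often a sandpile group is cyclic was asked by Lorenzini \cite{Lorenzini} and Wagner \cite{Wagner}. For dense random graphs, Clancy, Kaplan, Leake, Payne and Wood \cite{CKLPW} conjectured the answer, Wood \cite{Wood} determined the Sylow subgroups, and Nguyen and Wood \cite{NW1,NW2} proved the cyclicity laws, both directed and undirected. Those proofs use independent edges and degrees tending to infinity. At fixed degree, the counting methods of Huang \cite{Huang} and M\'esz\'aros apply to primes that are small compared with $n$.

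Two of our ideas come from earlier work. Nguyen and Wood \cite{NW1} confine the dangerous primes to the divisors of a determinant that has already been exposed. Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} bound the real corank of a random regular directed graph of large degree by combining switches with bounds on the level sets of null vectors; see also Cook \cite{Cook}. Our main new ingredient is a bound of this kind that holds modulo all large primes simultaneously, for every $d\geq3$.

The paper is arranged as follows. Section~2 puts the two models in a common form. Section~3 draws two consequences from sparsity and expansion. In section~4 we show that a harmonic function cannot concentrate on few values, and in section~5 we sharpen this to a bound on the number of switches that preserve it. Section~6 contains the proofs of Theorems~\ref{main} and~\ref{large}.

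\section{The Sandpile Group}

Let $G$ be $D_n$ or $H_n$. We regard the matchings of $H_n$ as involutions $\pi_1,\ldots,\pi_d$. In either case the Laplacian is
\[
(\Delta f)(x)=\sum_{j=1}^d f(\pi_jx)-df(x).
\]
Suppose $G$ is connected. Then $SP(G)$ is the cokernel of the integer matrix obtained by deleting the last row and column of $\Delta$. By the matrix-tree theorem its order counts spanning trees directed toward the last vertex, so $|SP(G)|\leq d^n$. The rows and columns of $\Delta$ sum to zero, so the cokernel of $\Delta$ itself is $\Z\oplus SP(G)$. Hence
\[
\rank_pSP(G)=\dim\ker_{\F_p}\Delta-1.
\]

It is convenient to symmetrize the directed model. For $H_n$, put $V=[n]$, $m_j=\pi_j$ and $x^*=x$. For $D_n$, let $V$ consist of two copies $[n]$ and $[n]^*$, let $x\mapsto x^*$ exchange them, and let $m_j$ be the involution of $V$ that sends $x\in[n]$ to $(\pi_jx)^*$. We call the copies of $[n]$ in $V$ its \emph{sides}. In both models the operator
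\[
(Lh)(x)=\sum_{j=1}^dh(m_jx)-d\,h(x^*),\qquad x\in V,
\]
is symmetric. We call $h:V\to\F_p$ \emph{harmonic} if $Lh=0$, and \emph{nontrivial} if it is nonconstant on each side. For $D_n$, a harmonic function is a pair consisting of a null vector of $\Delta^T$ and a null vector of $\Delta$. In both models a nontrivial harmonic function exists if and only if $p$ divides $|SP(G)|$.

Let $\Gamma$ be the $d$-regular multigraph on $V$ with edges $\{x,m_jx\}$. Let $\Gamma^+$ be $\Gamma$ together with, in the directed model, the edges $\{x,x^*\}$. Constants may depend on $d$, and ``with high probability'' means with probability tending to $1$. The following facts are standard; we recall their proofs.

\begin{lemma}\label{standard}
Each of the following holds with high probability.
\begin{enumerate}
\item[(i)] Given $\eta>0$, and $\delta>0$ small enough in terms of $\eta$, every set of $k\leq\delta n$ vertices of $G$ or of $\Gamma^+$ spans at most $(1+\eta)k$ edges.
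\item[(ii)] For some constant $\beta>0$, at least $\beta|U|$ edges of $\Gamma$ leave each set $U\subset V$ with $|U|\leq|V|/2$.
\item[(iii)] Given $R$, at most $\log n$ vertices of $\Gamma^+$ are within distance $R$ of a cycle of length at most $R$.
\item[(iv)] The permutation $\pi_1$ of $D_n$, or the graph $\pi_1\cup\pi_2$ in $H_n$, has at most $\log^2n$ cycles.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=\lfloor(1+\eta)k\rfloor+1$. The expected number of $k$-sets spanning $e$ edges of $G$ is at most $\binom nk2^{dk}(2k/n)^e\leq C^k(k/n)^{e-k}$. For small $\delta$ the sum over $k\leq\delta n$ is $o(1)$. Contracting the edges $\{x,x^*\}$ of $\Gamma^+$ gives back $G$, so (i) holds for $\Gamma^+$ as well.

For small sets, (ii) follows from (i). A given $k$-set is invariant under $m_j$ with probability at most $n^{O(1)}\binom{|V|}k^{-1/2}$. If at most $\varepsilon n$ edges of $m_j$ leave a set, then it differs from an invariant set in at most $\varepsilon n$ vertices. Since $d/2>1$, a union bound with $\varepsilon$ small gives (ii) for sets of linear size.

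The expected numbers of cycles in (iii) and (iv) are $O(1)$ and $O(\log n)$, so Markov's inequality applies.
\end{proof}

By (ii), the graph $G$ is connected with high probability. Moreover,
\begin{equation}\label{giant}
\begin{gathered}
\text{for small }\varepsilon,\text{ deleting at most }\varepsilon n\text{ edges from }\Gamma\text{ leaves a component}\\
\text{that contains all but }2\varepsilon n/\beta\text{ vertices.}
\end{gathered}
\end{equation}

\section{Sparse Expanders}

The two lemmas of this section use only Lemma~\ref{standard}. Set $R_0=5(d+2)$.

\begin{definition}
A set of edges of $\Gamma$ is \emph{scattered} if any two of them are at distance more than $2R_0$ in $\Gamma^+$, and the vertices within distance $R_0$ of any one of them span a tree in $\Gamma^+$.
\end{definition}

\begin{lemma}\label{support}
There is a constant $0<\gamma\leq1/2$ such that the following holds with high probability. Let $p>d$, let $S$ be the set of endpoints of a scattered set of edges (possibly empty), and let $\xi:V\to\F_p$ be a nonzero function with $L\xi=0$ off $S$. Then $\xi$ is nonzero on at least $\gamma n$ vertices.
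\end{lemma}

\begin{proof}
We work in $\Gamma^+$. Suppose the support of $\xi$ has fewer than $\gamma n$ vertices. Consider the subgraph formed by the edges that meet the support. Let $W$ be the vertex set of one of its components, and let $U$ be the part of the support in $W$. Then $|W|\leq(d+2)|U|$. Split $W\setminus U$ into the set $N_1$ of vertices with exactly one edge to $U$, and the set $N_2$ of the others. For $y\in N_1$, the value $(L\xi)(y)$ is $1$ or $-d$ times a nonzero value of $\xi$. Hence $N_1\subset S$.

Let $e_0$ count the edges inside $U$, and $e_2$ the edges from $U$ to $N_2$. Then $|N_2|\leq e_2/2$ and $|N_1|\geq3|U|-2e_0-e_2$. For small $\gamma$, Lemma~\ref{standard}(i) gives $e_0+e_2\leq1.1(|U|+e_2/2)$. Therefore $2e_0+e_2\leq2.5|U|$, and $|N_1|\geq|U|/2$.

Let $q\geq1$ be the number of scattered edges that meet $W$, so that $|U|\leq 2|N_1|\leq4q$. If $q\geq2$, then $W$ is connected and so contains $q$ disjoint paths of $R_0$ vertices, one starting from each of these edges. This gives $qR_0\leq|W|\leq4(d+2)q$, which is false. If $q=1$, then $|W|<R_0$, so $W$ spans a tree. Then $e_0+e_2\leq|U|+e_2/2-1$, which gives $|N_1|\geq|U|+2\geq3$. This contradicts $|N_1|\leq2q$.
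\end{proof}

\begin{lemma}\label{balls}
There is a constant $R$ such that the following holds with high probability. Let $Z$ be a space of functions $V\to\F_p$ of dimension at least $4$, each nonzero member of which is nonzero on at least $\gamma n$ vertices. Then for all but $n/5$ vertices $o$, the restriction of $Z$ to the ball of radius $R$ about $o$ in $\Gamma$ has dimension at least $4$.
\end{lemma}

\begin{proof}
Let $W(o,R)\subset Z^*$ be the span of the evaluations at the vertices of this ball. We show by induction on $i\leq4$ that for each $\varepsilon>0$ there is a constant $R$ with $\dim W(o,R)\geq i$ for all but $\varepsilon n$ vertices $o$. The case $i=0$ is trivial.

Suppose this holds for some $i<4$. Apply it with $\varepsilon$ much smaller than $\beta\gamma/d$, and let $U$ be the set of $o$ with $\dim W(o,R+1)>i$. If $|U|\leq\varepsilon n$, then all but $2\varepsilon n$ vertices satisfy $W(o,R)=W(o,R+1)$, with this space of dimension $i$. Two adjacent such vertices have the same space. By (\ref{giant}), a single subspace of dimension $i<\dim Z$ then contains the evaluations at all but fewer than $\gamma n$ vertices. A nonzero member of $Z$ annihilated by this subspace contradicts the hypothesis.

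Thus $|U|>\varepsilon n$. By Lemma~\ref{standard}(ii), all but an arbitrarily small proportion of the vertices lie within bounded distance of $U$. This proves the statement for $i+1$.
\end{proof}

\section{Level Sets}

There are too many primes below $d^n$ for a union bound. We will instead expose the equations for a harmonic function one at a time, and guess the prime when it first makes a difference.

Suppose that linear forms $F_1,\ldots,F_N$ are revealed in turn, where $N\leq6n$. Each has integer coefficients whose absolute values sum to at most $2d$. An \emph{observer} chooses $t_0\in\{0,\ldots,N\}$ uniformly, and works over $\Q$ until $F_1,\ldots,F_{t_0}$ have been revealed. It then chooses uniformly a prime $q$ modulo which these forms have smaller rank than over $\Q$, and works over $\F_q$ from then on. If there is no such prime it stays with $\Q$. We call the observer \emph{faithful to $p$} if it uses only the fields $\Q$ and $\F_p$, and the following two conditions hold.
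\begin{enumerate}
\item[(F1)] At each stage, an integer form lying in the span of the revealed forms over the current field also lies in their span modulo $p$.
\item[(F2)] With at most one exception, each $F_i$ lying in the span of its predecessors modulo $p$ also lies in their span over the field in use just before it is revealed.
\end{enumerate}

\begin{lemma}\label{observer}
Let $n$ be large. For each prime $p$ and each sequence of forms as above, the observer is faithful to $p$ with probability at least $n^{-3}$.
\end{lemma}

\begin{proof}
Let $t$ be the first index at which $F_1,\ldots,F_t$ have smaller rank modulo $p$ than over $\Q$. The primes that lower this rank all divide a nonzero minor of size at most $(2d)^N$, so there are $O(n)$ of them. Hence with probability at least $n^{-3}$ we have $t_0=t$ and $q=p$. Before time $t$ the two ranks agree, and a rank modulo $p$ never exceeds the rank over $\Q$. This gives (F1), and it gives (F2) with $F_t$ as the exception. If there is no such $t$, the same holds when $t_0=N$.
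\end{proof}

We also need an anticoncentration bound. The proof follows Hal\'asz \cite{Halasz}.

\begin{lemma}\label{spread}
Given $\gamma',\varepsilon>0$, there is a $k_0$ with the following property. Let $k\geq k_0$ and $s\geq1$. Let $Y_1,\ldots,Y_k$ be independent random elements of $\F_p$, each lying in any given set of $s$ elements with probability at most $1-\gamma'$. Then their sum lies in any given set of $s$ elements with probability at most $s/p+\varepsilon$. For finitely supported variables in $\Q$, the same holds with the bound $\varepsilon$.
\end{lemma}

\begin{proof}
Truncate the atoms of the law of $Y_i$ at $\gamma'/2s$. The remaining mass is at least $(s+1)\gamma'/2s$: either $s+1$ atoms were cut, or nothing was cut outside a set of $s$ elements. So with probability at least $\gamma'/2$, the variable $Y_i$ is drawn from a law $\nu_i$ whose atoms are at most $1/r$, where $r=s+1\geq2$. It therefore suffices to show that a convolution of $m\geq2$ such laws has atoms at most $1/p+O(1/(r\sqrt m))$. By Fourier inversion and H\"older's inequality, this follows from
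\begin{equation}\label{fourier}
\sum_{\xi\neq0}|\hat\nu(\xi)|^m=O\big(p/(r\sqrt m)\big)
\end{equation}
for a single such law $\nu$.

Put $\psi=1-|\hat\nu|^2$ and $S_u=\{\xi:\psi(\xi)\leq u\}$. Parseval's identity gives $\sum|\hat\nu|^2\leq p/r$, so $|S_{1/4}|\leq4p/3r<p$. If $Y,Y'$ are independent with law $\nu$, then $\psi(\xi)=\frac12\EE|1-e^{2\pi i\xi(Y-Y')/p}|^2$, so $\sqrt\psi$ is subadditive. For $0<u\leq1/4$, the sum of $\lfloor1/(2\sqrt u)\rfloor$ copies of $S_u$ thus lies in $S_{1/4}$. The Cauchy--Davenport theorem gives $|S_u|-1\leq6\sqrt u\,p/r$. Since $|\hat\nu|^m\leq e^{-m\psi/2}$, this bounds the part of (\ref{fourier}) over $S_{1/4}$. The rest is at most $(3/4)^{m/2-1}p/r$.

The statement for $\Q$ follows by reduction modulo a large prime.
\end{proof}

\begin{prop}\label{levels}
For every $\alpha>0$ there is a $c>0$ such that the following holds with high probability. Let $p>d$ be any prime, and let $f:[n]\to\F_p$ be a nonconstant null vector of $\Delta$ or of $\Delta^T$. Then every set $B\subset\F_p$ with $|B|\leq c\min(p,n)$ satisfies $|f^{-1}(B)|\leq\alpha n$.
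\end{prop}

The idea is to walk along the cycles of the graph in Lemma~\ref{standard}(iv). The equation at one vertex determines the value of $f$ at the next. Each step also brings in a nearly independent sample of $f$, and so after a few steps the value is unlikely to be in $B$.

\begin{proof}
Since inverses of uniform permutations are uniform, it suffices to treat $\Delta f=0$. Assume $\alpha\leq1/2$. We choose constants in the following order. Let $k$ be so large that Lemma~\ref{spread} applies to $\lfloor(k-1)/2\rfloor$ variables with $\gamma'=\gamma/2$ and $\varepsilon=\alpha/400$. Let $\delta\leq\alpha/(1200dk)$ be so small that Lemma~\ref{standard}(i) holds with $\eta=\alpha/(8dk)$ for sets of at most $d\delta n$ vertices. The constant $\theta\leq\alpha/(400k)$ will be fixed at the end. Put
\[
m=\lceil2/\theta^2\rceil,\qquad c=2^{-m-1}\alpha,\qquad N=\lfloor\delta n/k\rfloor.
\]

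\emph{Labels.} Suppose that $p,f,B$ violate the conclusion. Let $K(\ell)$ be the number of values that $f$ takes at least $\ell$ times. Since $\sum_{i=1}^m2^iK(2^i)\leq2n$, there is an $\ell\in\{2,4,\ldots,2^m\}$ for which $K=K(\ell)$ satisfies $K\ell\leq\theta^2n$. Call these $K$ values \emph{popular}. The unpopular values in $B$ account for fewer than $2^mcn=\alpha n/2$ vertices. Let $s$ be the least number of popular values that together account for more than $\alpha n/2$ vertices. Then $1\leq s\leq cp$.

The $s$ most popular values account for at most $(1-\gamma)n$ vertices. For $s=1$ this follows from Lemma~\ref{support}, applied to $f$ minus a constant (extended by zero to the other side, for $D_n$). For $s\geq2$ they account for at most $\alpha n$ vertices, by minimality.

Number the popular values in any of the $K!$ possible ways, and give the label $0$ to all other values. This yields a labeling $\chi:[n]\to\{0,\ldots,K\}$. Its \emph{type} is $(n_0,\ldots,n_K)$, where $n_a=|\chi^{-1}(a)|$. The type determines $s$ and the set $B_0$ of the $s$ most frequent nonzero labels, ties being broken in numerical order.

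\emph{Orderings.} The \emph{spine} is $\pi_1$ for $D_n$, and $(\pi_1,\pi_2)$ for $H_n$. The images of $x$ under the remaining $\pi_j$ are its \emph{partners}. Every vertex has at least one partner, as $d\geq3$. Condition on the isomorphism type of the spine, which we may assume has at most $\log^2n$ cycles. Lay out a model of the spine on positions $1,\ldots,n$, traversing its cycles one after another. Call the $n$ cyclic shifts of this layout the \emph{shapes}. For any fixed shape, the spine is obtained by placing the vertices in the positions according to a uniform ordering $x_1,\ldots,x_n$.

All but $O(\log^2n)$ positions $t$ are \emph{regular}, meaning that $\pi_1x_t=x_{t+1}$ for $D_n$, or that $\{\pi_1x_t,\pi_2x_t\}=\{x_{t-1},x_{t+1}\}$ for $H_n$. At a regular position,
\begin{equation}\label{recursion}
f(x_{t+1})=df(x_t)-\iota f(x_{t-1})-\sum_{y\text{ a partner of }x_t}f(y),
\end{equation}
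where $\iota=0$ for $D_n$ and $\iota=1$ for $H_n$.

Divide the first $kN$ positions into $N$ \emph{blocks} of length $k$. By averaging, for one of the $n$ shapes at least $\alpha N/2$ blocks end at a vertex whose label is in $B_0$. Now list $x_1$, its partners, $x_2$, its partners, and so on through position $kN$. Call a position \emph{stale} if it contributes a repeated entry to the list. Consider the subgraph formed by the spine edges and partner edges traversed in making the list. Apart from $O(\log^2n)$ positions, each new vertex arrives with a new edge, and each stale position adds a new edge with no new vertex. By Lemma~\ref{standard}(i), there are at most $\eta dkN+O(\log^2n)\leq\alpha N/7$ stale positions.

Fix a shape, a value of $\ell$, and a labeling $\chi$ whose type has the properties found above. Given the partners, call an ordering \emph{bad} if it has the two properties in the last paragraph, and the resulting graph admits $p$ and $f$ as above with labeling $\chi$. There are $n!/\prod_an_a!$ labelings of each type, and $n!$ orderings, and each $f$ gives $K!$ labelings. So the probability that the proposition fails is at most $o(1)$ plus
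\begin{equation}\label{union}
\sum_{\text{shape},\ \ell,\ \text{type}}\frac{\EE\,\#\{\text{bad orderings}\}}{K!\prod_{a=0}^Kn_a!}.
\end{equation}
We write $e^{\pm\kappa n}$ for factors in which $\kappa$ depends on $\theta$ and tends to $0$ with $\theta$. Since $K\leq\theta^2n$, the sum (\ref{union}) has at most $e^{\kappa n}$ terms.

\emph{A random search.} We now describe a random procedure that builds an ordering, looking at the partners of a vertex only after placing it. Introduce one variable for each nonzero label, and one for each vertex of label $0$. Let $X_x$ be the variable belonging to the vertex $x$; there are $K+n_0$ variables in all. Step $t$ chooses $x_{t+1}$. If $t$ is regular, the right side of (\ref{recursion}) defines a known linear form $\Lambda_t$ in the variables, and after the step we reveal the form $X_{x_{t+1}}-\Lambda_t$ to an observer. Before the step, call a variable $X$ \emph{implied} if $X-\Lambda_t$ lies in the span of the revealed forms over the observer's current field. Put $w=(K+1)/\theta$.

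Step $0$ and the irregular steps are \emph{free}, and each regular step is free with probability $\theta$, independently. At a free step, choose a uniform label in $\{0,\ldots,K\}$, and then a uniform unplaced vertex with that label. At any other step, if the variable of some nonzero label is implied, choose a uniform unplaced vertex with the least such label. If none is implied, choose an unplaced vertex of label $0$, giving weight $w$ to those whose variables are implied and weight $1$ to the others. Stop if there is no vertex to choose.

Fix the partners and a bad ordering, with its $p$ and $f$. We claim that the search produces this ordering, with the observer faithful to $p$, with probability at least
\begin{equation}\label{search}
e^{-\kappa n}\Big/K!\prod_{a=0}^Kn_a!\,.
\end{equation}
Fix a faithful choice for the observer. By (F1), every variable implied at step $t$ has $f$-value $f(x_{t+1})$. Write $\rho$ for the number of unplaced vertices with the same label as $x_{t+1}$. There are three cases.
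\begin{itemize}
\item If $t$ is regular, $\chi(x_{t+1})\neq0$ and $X_{x_{t+1}}$ is implied, then no other variable is implied. The right vertex is chosen with probability at least $(1-\theta)/\rho$.
\item If $t$ is regular and $\chi(x_{t+1})=0$, then the implied variables belong to fewer than $\ell$ vertices, all of label $0$. The right vertex is chosen with probability at least $(1-\theta)/(\rho+w\ell)$. We gain a further factor $w$ if $X_{x_{t+1}}$ is implied. Let $r$ be the number of steps with this gain.
\item In all other cases, a free step chooses the right vertex with probability at least $1/(w\rho)$.
\end{itemize}
By (F2), there are at most $K+n_0+1$ regular steps at which $X_{x_{t+1}}$ is not implied. At least $n_0-r-O(\log^2n)$ of them fall in the second case. So the third case occurs at most $K+r+O(\log^2n)$ times. Multiplying, and using Lemma~\ref{observer}, we obtain the lower bound
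\[
n^{-3}(1-\theta)^n\,w^{-K-O(\log^2n)}\prod_{i=1}^{n_0}\frac1{i+w\ell}\;\prod_{a=1}^K\frac1{n_a!}.
\]
Here $w\ell\leq2\theta n$, so $\prod_{i\leq n_0}(i+w\ell)\leq e^{\kappa n}n_0!$. Also $w^K\leq e^{K+1}\theta^{-K}K!\leq e^{\kappa n}K!$. This proves (\ref{search}).

\emph{The search rarely succeeds.} Now let the partners be random. Call a block a \emph{hit} if it has the following properties.
\begin{itemize}
\item Its last vertex has a label in $B_0$, none of its positions is stale, the steps that fill it are regular, and the observer's field does not change during these steps.
\item This field is $\Q$, or is $\F_q$ with $q>d$ and $s\leq cq$.
\item When the block begins, the revealed forms have a common zero $\varphi$ over this field at which the variables of the $K$ nonzero labels take distinct values.
\end{itemize}
Suppose that the search produces a bad ordering and the observer is faithful to its prime $p$. Then the last two properties hold for every block. Over $\F_p$ we may take $\varphi=f$. Over $\Q$ a generic zero will do, since by (F1) no difference of two label variables lies in the span. So there are at least $\alpha N/2-\alpha N/7-O(\log^2n)\geq\alpha N/4$ hits.

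We show that, given the past, a block is a hit with probability at most $\alpha/100$. Fix $\varphi$ at the start of the block, defined on the nonzero labels and on the vertices listed so far. Extend it as the block is filled. A new partner of label $0$ receives an independent uniform value from $\{1,\ldots,2s\}$. A new vertex $x_{t+1}$ of label $0$ receives the value $\varphi(\Lambda_t)$. If no step is free and no position is stale, then $\varphi$ remains a zero of the revealed forms, and so satisfies (\ref{recursion}) throughout the block. The value at the last vertex is then a quantity determined by the past, plus a linear combination of the values at the partners of the first $k-1$ vertices of the block. Up to sign the coefficients are $c_0,\ldots,c_{k-2}$, where
\[
c_{-1}=0,\qquad c_0=1,\qquad c_{i+1}=dc_i-\iota c_{i-1}.
\]
No two consecutive coefficients vanish.

If $x_t$ has not been listed before, each of its partners is uniform on a set of at least $n-2\delta n-1$ vertices. So, apart from an event of probability at most $3dk\delta$, we can couple these partners with independent uniform vertices for as long as no position is stale. Let $\lambda\leq1-\gamma$ be the proportion of vertices with labels in $B_0$. The value assigned to a uniform vertex lies in any given set of $s$ elements with probability at most $\lambda+(1-\lambda)/2\leq1-\gamma/2$. A hit requires the final value to be one of the $s$ values of $\varphi$ on $B_0$. By Lemma~\ref{spread}, and allowing for a free step, the conditional probability of a hit is at most
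\[
c+\alpha/400+3dk\delta+k\theta\leq\alpha/100.
\]

The probability of at least $\alpha N/4$ hits is therefore at most $(4e/100)^{\alpha N/4}\leq e^{-\alpha N/4}$. Comparing with (\ref{search}), we see that (\ref{union}) is at most $e^{\kappa n-\alpha N/4}$. As $N/n$ tends to the constant $\delta/k$, which does not depend on $\theta$, this tends to zero when $\theta$ is small.
\end{proof}

\section{Collisions}

For a function $h$ on $V$ and $j\in[d]$, let
\[
\Coll_j(h)=\#\big\{(a,b)\in[n]^2: h(a)=h(b)\text{ and }h(m_ja)=h(m_jb)\big\}.
\]
We call such pairs \emph{collisions}. Exchanging the partners under $m_j$ of a colliding pair keeps a harmonic function harmonic.

\begin{prop}\label{collisions}
There are constants $C,c_1,P_0>0$ such that for $P\geq P_0$ the following holds with probability at least $1-C2^{-c_1P}-o(1)$. For every prime $p>P$, every nontrivial harmonic function $h:V\to\F_p$ and every $j$,
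\begin{equation}\label{collbound}
\Coll_j(h)\leq C\big(n+n^2p^{-3/2}\big).
\end{equation}
\end{prop}

Collisions are extra linear equations satisfied by $h$. They make some of the equations $Lh=0$ redundant, and a redundant equation tells us where an edge must go. If collisions were plentiful, we could predict edges of the random graph more often than chance allows.

\begin{proof}
Fix $j$. Divide $[n]$ into classes according to the pair $(h(a),h(m_ja))$. For $\mu$ a power of two, let $s_\mu$ be the number of vertices in classes of size in $[\mu,2\mu)$. We will show, for suitable constants $C_0,\mu_0\geq 1$, that
\begin{equation}\label{dyadic}
s_\mu\,\mu^2\min(s_\mu,p)^3\leq C_0n^3\qquad\text{for all }\mu\geq\mu_0.
\end{equation}
This suffices. Indeed, $\Coll_j(h)\leq2\mu_0n+2\sum_{\mu\geq\mu_0}\mu s_\mu$, and $\mu\leq s_\mu$ whenever $s_\mu>0$. The terms with $0<s_\mu\leq p$ have $\mu=O(n^{1/2})$ and $\mu s_\mu=O(n^{3/4}\mu^{1/2})$, so they sum to $O(n)$. The others have $\mu s_\mu\leq\min(\mu n,\,C_0n^3p^{-3}/\mu)$, so they sum to $O(n^2p^{-3/2})$.

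Take $R$ from Lemma~\ref{balls}. Consider the words $w$ of length at most $R$ in $m_1,\ldots,m_d$ with no two consecutive letters equal, and let $M$ be their number. The vertices $wo$ make up the ball of radius $R$ about $o$ in $\Gamma$. Write $w'$ for $w$ with its leftmost letter removed. We assume that $G$ satisfies the conclusions of Lemmas~\ref{standard}, \ref{support} and~\ref{balls}, and of Proposition~\ref{levels} with $\alpha=1/(10M)$. Call such a graph \emph{typical}.

\emph{An experiment.} Let $1\leq t\leq n$. Independently of $G$, choose $t$ uniform triples $(a,b,b')\in[n]^3$ and $t$ uniform \emph{roots} $o_1,\ldots,o_t\in[n]$. Introduce a variable $X_x$ for each $x\in V$, and put
\[
E_x=\sum_{i=1}^dX_{m_ix}-dX_{x^*}.
\]
Each triple gives four forms, which we call \emph{hints}:
\[
X_a-X_b,\qquad X_a-X_{b'},\qquad X_{m_ja}-X_{m_jb},\qquad X_{m_ja}-X_{m_jb'}.
\]
The experiment fails unless the $Mt$ vertices $wo_i$ are distinct and belong to no triple. If it does not fail, call $w'o_i$ the \emph{parent} of $wo_i$, and put $V_w=\{wo_1,\ldots,wo_t\}$.

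Reveal the triples, the roots, the unordered sets $V_w$, and all edges other than those joining a vertex to its parent. Given this information, the parent maps $V_w\to V_{w'}$ are independent uniform bijections. We now know the hints, and the forms $E_x$ for $x$ outside the balls. List these forms first. Then go through the nonempty words $w$ in order of decreasing length, and through each $V_w$ in a fixed order. At $x\in V_w$, only the edge to the parent is unknown. Reveal the parent and add $E_x$ to the list. Finally add the forms $E_{o_i}$.

Say that the step at $x\in V_w$ is \emph{forced} over a given field if the parent of $x$ is the only vertex of $V_{w'}$ that would put $E_x$ in the span of the earlier forms. Given the past, a step is forced with probability at most the reciprocal of the number of unused vertices of $V_{w'}$. Hence $v$ prescribed steps in $V_w$ are all forced with conditional probability at most $1/v!\leq e^tt^{-v}$. Summing over sets of steps, we get
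\begin{equation}\label{forced}
\PP(\text{at least }u\text{ steps are forced})\leq(2e)^{Mt}\,t^{-u}.
\end{equation}
This holds over any fixed field. It also holds over the current field of an observer watching the list.

\emph{Many collisions force many steps.} Suppose that $G$ is typical and that (\ref{dyadic}) fails for some $p,h,\mu$. Write $s=s_\mu$. Since $\mu\leq s$, we have $s\geq\sqrt n$. Put $t=\lfloor c_2\min(s,p)\rfloor$ for a small constant $c_2$. If $P_0$ is large, then $t\geq\frac12c_2\min(s,p)$.

Choose the triples one at a time, each within a single class of size in $[\mu,2\mu)$, so that the $3t$ edges $\{x,m_jx\}$ at their members are distinct and scattered. There are at least $s\mu^2$ triples within such classes. At each stage, the vertices too close to an earlier edge or to a short cycle number $O(t+\log n)\leq s/100$, and each lies in at most $12\mu^2$ of these triples. Only $O(s\mu)$ triples have two members too close together. So if $\mu_0$ is large, there are at least $s\mu^2/2$ choices at each stage.

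The $4t$ hints are linearly independent, and $h$ is a common zero of them. Let $Z$ be the space of functions $\xi:V\to\F_p$ for which $\sum_x\xi(x)E_x$ lies in the span of the hints. As $L$ is symmetric, $\sum_x\xi(x)E_x=\sum_y(L\xi)(y)X_y$. So $Z$ is the preimage under $L$ of a space of dimension $4t$, and $\dim Z\geq4t$. By Lemma~\ref{support}, every nonzero member of $Z$ is nonzero on at least $\gamma n$ vertices.

Next choose the roots one at a time, marking four vertices in each ball, so that the evaluations at all marked vertices are linearly independent on $Z$. At each stage, the subspace of $Z$ vanishing at the earlier marks has dimension at least $4$. By Lemma~\ref{balls}, all but $n/5$ roots allow four new marks. At most $n/10$ roots make the experiment fail, if $c_2$ is small. We also require that $h$ be injective on every $V_w$. For each $w$ this forbids fewer than $t$ values of $h(wo_i)$, so by Proposition~\ref{levels} it excludes at most $M\alpha n=n/10$ roots in all. At least $n/2$ choices remain at each stage.

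Given $G$, the experiment therefore makes choices of this kind with probability at least
\begin{equation}\label{lucky}
\Big(\frac{s\mu^2}{4n^3}\Big)^t\geq\Big(\frac{C_0c_2^3}{32\,t^3}\Big)^t\geq2^t(2e)^{Mt}\,t^{-3t},
\end{equation}
where we fix $C_0$ large enough for the last inequality.

Suppose it does so. Let $T$ be the union of the balls. The restriction of $Z$ to $T$ is the space of linear relations among the forms $E_x$, $x\in T$, modulo the forms listed first. Its dimension is at least $4t$. So at least $4t$ of these forms lie in the span of their predecessors over $\F_p$, and at least $3t$ of them belong to vertices other than roots. Each of these $3t$ steps is forced over $\F_p$. Indeed, two possible parents $y,y'\in V_{w'}$ would put $X_y-X_{y'}$ in the span, and so give $h(y)=h(y')$. By (F1) and (F2), at least $3t-1$ steps are forced over the current field of an observer faithful to $p$.

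\emph{Conclusion.} Fix $p\leq\sqrt n$ and $t$. By (\ref{forced}) and (\ref{lucky}), the probability that $G$ is typical and (\ref{dyadic}) fails with these values of $p$ and $t$ is at most $2^{-t}$. Here $t\geq c_2p/2$, so the sum over $t$ and over $P<p\leq\sqrt n$ is $O(2^{-c_2P/2})$.

Now fix only $t$. By (\ref{forced}), (\ref{lucky}) and Lemma~\ref{observer}, the probability that $G$ is typical and (\ref{dyadic}) fails with this value of $t$ for some $p>\sqrt n$ is at most $n^3t\,2^{-t}$. Here $t\geq c_2\sqrt n/2$, so the sum over $t$ is $o(1)$.
\end{proof}

\section{Proofs of the Main Theorems}

For $j\in[d]$ and $a,b\in[n]$, the \emph{switch} $(j,a,b)$ conjugates $m_j$ by the transposition of $a$ and $b$. It is an involution on the sample space of either model, which carries the uniform measure. Write $\delta_x$ for the indicator function of $x$, and put
\[
u=\delta_a-\delta_b,\qquad v=\delta_{m_ja}-\delta_{m_jb}.
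\]
Call the switch \emph{effective} for $G$ and $p$ if $u$ and $v$ are linearly independent as functionals on $\ker_{\F_p}L$. In that case $a,b,m_ja,m_jb$ are distinct, and the new graph $G'$ has operator $L'=L-uv^T-vu^T$. Moreover
\begin{equation}\label{newkernel}
\ker L'=\{h\in\ker L:\ u\cdot h=v\cdot h=0\}.
\end{equation}
Indeed, if $L'h=0$ then $Lh=(v\cdot h)u+(u\cdot h)v$. Pairing with $\ker L$ shows that both coefficients vanish. The reverse inclusion is clear.

\begin{lemma}\label{effective}
There is a constant $\alpha>0$ such that the following holds with high probability. For every sufficiently large prime $p$ with $\rank_pSP(G)\geq2$, at least $\alpha n^2$ switches are effective.
\end{lemma}

\begin{proof}
Take $\alpha$ small in terms of $\beta$ and $d$. By Proposition~\ref{levels}, we may assume that no nonconstant null vector of $\Delta$ or $\Delta^T$ takes any value more than $\alpha n$ times.

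For $D_n$, the kernel of $L$ is the direct sum of its parts on the two sides, and $u$ and $v$ are supported on different sides. So a switch is effective as soon as a fixed nontrivial harmonic function has $u\cdot h\neq0$ and $v\cdot h\neq0$. For each $j$ this holds for all but $2\alpha n^2$ pairs $(a,b)$.

For $H_n$, let $f_1,f_2$ be harmonic and independent modulo constants, and let $F=(f_1,f_2)$. Each affine line in $\F_p^2$ contains $F(x)$ for at most $\alpha n$ vertices $x$. Suppose there are fewer than $\alpha n^2$ effective switches, and fix $j$. Call $a$ and $b$ \emph{aligned} if $F(a)-F(b)$ and $F(m_ja)-F(m_jb)$ are linearly dependent. A pair that is not aligned gives an effective switch. So at least $n/2$ vertices are aligned with all but $2\alpha n$ vertices. Among them we can find an aligned pair $a_1,a_2$ with $F(a_1)\neq F(a_2)$. There are then $\kappa_j\in\F_p$ and $z\in\F_p^2$ with $F(m_ja_i)=\kappa_jF(a_i)+z$ for $i=1,2$.

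Suppose $x$ is aligned with both $a_i$, and $F(x)$ is off the line through $F(a_1)$ and $F(a_2)$. Then $F(m_jx)-\kappa_jF(x)-z$ is a multiple of each of the independent vectors $F(x)-F(a_i)$, so it is zero. Taking first coordinates, we find $z_j\in\F_p$ such that
\[
f_1(m_jx)=\kappa_jf_1(x)+z_j\qquad\text{for all but }5\alpha n\text{ vertices }x.
\]
Now $f_1$ takes at least two values on any set of more than $\alpha n$ vertices. Since $m_j$ is an involution, it follows that $\kappa_j=\pm1$ and $(\kappa_j+1)z_j=0$. Since $f_1$ is harmonic, it follows that $\sum_j\kappa_j=d$ in $\F_p$. As $p>d$, every $\kappa_j$ equals $1$, and every $z_j$ equals $0$. So $f_1$ takes equal values at the two ends of all but $5d\alpha n$ edges. By (\ref{giant}) it is constant on more than half the vertices, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
By increasing $C$ we may assume that $P$ exceeds any given constant. Let $\mathcal G$ be the set of graphs that are connected and satisfy the conclusions of Lemma~\ref{effective}, of Proposition~\ref{levels} with $\alpha=1/2$, and of Proposition~\ref{collisions} for $p>P$. Its complement has probability $O(2^{-c_1P})+o(1)$. For a prime $p>P$, let $\mathcal B_p$ be the set of $G\in\mathcal G$ with $\rank_pSP(G)\geq2$ in the directed model, or $\rank_pSP(G)\geq3$ in the undirected model. Let $\mathcal A_p$ be the set of connected graphs $G'$ for which $p$ divides $|SP(G')|$.

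Apply an effective switch $(j,a,b)$ to $G\in\mathcal B_p$, obtaining $G'$. Then $G'$ is connected. Otherwise the indicator function of a component would be harmonic on $G'$, and hence on $G$ by (\ref{newkernel}), contrary to Proposition~\ref{levels}. By (\ref{newkernel}), the Sylow rank drops by one in the directed model, and by two in the undirected model. So $G'\in\mathcal A_p$.

We now count the ways of arriving at a given $G'\in\mathcal A_p$. Fix a nontrivial harmonic function $h$ on $G'$. If $G'$ arises from $G$ by the effective switch $(j,a,b)$, then $h$ is harmonic on $G$ with $h(a)=h(b)$ and $h(m_ja)=h(m_jb)$, by (\ref{newkernel}). The switch therefore leaves the function $h\circ m_j$ unchanged. Thus $(a,b)$ is a collision of $h$ in $G'$, and $\Coll_j(h)$ is the same in $G'$ as in $G$, where it satisfies (\ref{collbound}). Since $G'$ and $(j,a,b)$ determine $G$, there are $O(n+n^2p^{-3/2})$ ways in all. Together with Lemma~\ref{effective}, this gives
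\[
\PP(\mathcal B_p)\leq C'\big(n^{-1}+p^{-3/2}\big)\,\PP(\mathcal A_p).
\]
A connected graph has $|SP(G')|\leq d^n$, so it belongs to $O(n/\log n)$ of the sets $\mathcal A_p$. Hence $\sum_p\PP(\mathcal A_p)=O(n/\log n)$, and
\[
\sum_{p>P}\PP(\mathcal B_p)=O\big(1/\log n\big)+O\big(P^{-1/2}\big).\qedhere
\]
\end{proof}

For the small primes we use M\'esz\'aros's theorems \cite[Theorems 1.1 and 1.2]{Meszaros}. For any fixed finite set of primes, the Sylow subgroups converge jointly in distribution to independent random groups. For $D_n$, a $p$-group $A$ has the limiting probability $|\mathrm{Aut}(A)|^{-1}\prod_{i\geq1}(1-p^{-i})$ of Cohen and Lenstra \cite{CL}. For $H_n$ the limit is the law found by Wood \cite{Wood} for dense graphs, except when $p=2$ and $d$ is even. In that case Wood's probability is multiplied by $2^{\rank A}$ if $\rank A$ is odd, and by $0$ otherwise. Under these laws the rank equals $k$ with probability $a_p(k)$ and $b_p(k)$ respectively \cite{CL,Wood}.

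\begin{proof}[Proof of Theorem~\ref{main}]
Let $r\geq1$ for $D_n$, or $r\geq2$ for $H_n$. By Theorem~\ref{large}, the probability that $\rank SP(G)\leq r$ differs by at most $CP^{-1/2}+o(1)$ from the probability that $\rank_pSP(G)\leq r$ for all $p\leq P$. By M\'esz\'aros's theorems, the latter tends to the product of the stated factors over $p\leq P$. Now let $P\to\infty$. For the last assertion, note that
\[
a_p(0)+a_p(1)=\Big(1+\frac1{p^2-p}\Big)\prod_{i\geq2}(1-p^{-i}),
\]
and that $\prod_p\big(1+1/(p^2-p)\big)=\zeta(2)\zeta(3)/\zeta(6)$.
\end{proof}

The same argument gives more than the rank. Delete the largest invariant factor of $SP(D_n)$, or the two largest of $SP(H_n)$. The Sylow $p$-subgroup of what remains is determined by that of $SP(G)$. By Theorem~\ref{large}, it is trivial for all $p>P$ outside an event of probability $CP^{-1/2}+o(1)$. So the remaining group converges in distribution to a random finite abelian group. In particular its order, and the rank of $SP(G)$, are bounded in probability.

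For even $n$, the graph $H_n$ is simple with probability bounded away from zero, and conditioned on this it is contiguous to the uniform simple $d$-regular graph \cite{Janson,MRRW}. Both of the boundedness statements just made therefore hold for the uniform model as well.

Finally, we explain where the method stops. An effective switch lowers the Sylow rank of an undirected graph by two. Starting from rank exactly two, it leads to a graph whose number of spanning trees is prime to $p$, and our count gives nothing. We expect the formula of Theorem~\ref{main} to hold for $H_n$ when $r=1$ too. For odd $d$, this would make $SP(H_n)$ cyclic with limiting probability $\prod_{i\geq1}\zeta(2i+1)^{-1}$, as for dense graphs.

\begin{thebibliography}{99}

\bibitem{CKLPW} J. Clancy, N. Kaplan, T. Leake, S. Payne and M. M. Wood, On a Cohen--Lenstra heuristic for Jacobians of random graphs, \emph{J. Algebraic Combin.} \textbf{42} (2015), 701--723.

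\bibitem{CL} H. Cohen and H. W. Lenstra, Jr., Heuristics on class groups of number fields, in \emph{Number Theory, Noordwijkerhout 1983}, Lecture Notes in Math. \textbf{1068}, Springer, 1984, 33--62.

\bibitem{Cook} N. A. Cook, On the singularity of adjacency matrices for random regular digraphs, \emph{Probab. Theory Related Fields} \textbf{167} (2017), 143--200.

\bibitem{Halasz} G. Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, \emph{Period. Math. Hungar.} \textbf{8} (1977), 197--211.

\bibitem{Huang} J. Huang, Invertibility of adjacency matrices for random $d$-regular graphs, \emph{Duke Math. J.} \textbf{170} (2021), 3977--4032.

\bibitem{Janson} S. Janson, Random regular graphs: asymptotic distributions and contiguity, \emph{Combin. Probab. Comput.} \textbf{4} (1995), 369--405.

\bibitem{Levine} L. Levine, The sandpile group of a tree, \emph{European J. Combin.} \textbf{30} (2009), 1026--1035.

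\bibitem{LLTTY} A. E. Litvak, A. Lytova, K. Tikhomirov, N. Tomczak-Jaegermann and P. Youssef, The rank of random regular digraphs of constant degree, \emph{J. Complexity} \textbf{48} (2018), 103--110.

\bibitem{Lorenzini} D. Lorenzini, Smith normal form and Laplacians, \emph{J. Combin. Theory Ser. B} \textbf{98} (2008), 1271--1300.

\bibitem{Meszaros} A. M\'esz\'aros, The distribution of sandpile groups of random regular graphs, \emph{Trans. Amer. Math. Soc.} \textbf{373} (2020), 6529--6594. arXiv:1806.03736.

\bibitem{MRRW} M. Molloy, H. Robalewska, R. W. Robinson and N. C. Wormald, 1-factorizations of random regular graphs, \emph{Random Structures Algorithms} \textbf{10} (1997), 305--321.

\bibitem{NW1} H. H. Nguyen and M. M. Wood, Random integral matrices: universality of surjectivity and the cokernel, \emph{Invent. Math.} \textbf{228} (2022), 1--76.

\bibitem{NW2} H. H. Nguyen and M. M. Wood, Local and global universality of random matrix cokernels, \emph{Math. Ann.} \textbf{391} (2025). arXiv:2210.08526.

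\bibitem{Toumpakari} E. Toumpakari, On the sandpile group of regular trees, \emph{European J. Combin.} \textbf{28} (2007), 822--842.

\bibitem{Wagner} D. G. Wagner, The critical group of a directed graph, arXiv:math/0010241.

\bibitem{Wood} M. M. Wood, The distribution of sandpile groups of random graphs, \emph{J. Amer. Math. Soc.} \textbf{30} (2017), 915--958.

\end{thebibliography}

\end{document}
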